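\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\BPP}{\mathrm{BPP}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\REC}{\mathrm{REC}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\EXPSPACE}{\mathrm{EXPSPACE}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\ptt}{\leq^{\rm p}_{\rm tt}}

\begin{document}

\title{Polynomial Space and Advice from Random Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Buhrman, Fortnow, Kouck\'y and Loff proved that every set in BPP is
polynomial-time truth-table reducible to the set $R_K$ of strings of high
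plain Kolmogorov complexity, whichever universal machine defines $R_K$. We
determine exactly which sets have this property. A decidable set has it if and
only if it is in PSPACE/poly. An arbitrary set has it if and only if it is in
PSPACE/poly and its restriction to lengths at most $n$ can be computably
approximated with $O(\log n)$ changes. In particular all of PSPACE reduces
non-adaptively to $R_K$, and so do sets of arbitrarily high time complexity,
while some set in EXPSPACE fails to reduce for some universal machine.
\end{abstract}

\section{Introduction}

A string is random when no program shorter than the string prints it. The set
$R_K$ of these strings is undecidable, but it is far from clear how much of
its information an efficient algorithm can reach. Throughout, $K$ is
\emph{plain} Kolmogorov complexity.

Allender et al.~\cite{ABKMR} proved $\PSPACE\subseteq\mathrm{P}^{R_K}$, and
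Hirahara~\cite{HirB} raised this to $\mathrm{EXP}^{\NP}$. Both reductions are
adaptive. For non-adaptive reductions, Buhrman, Fortnow, Kouck\'y and
Loff~\cite{BFKL} proved $\BPP\ptt R_K$. Their theorem holds for every
universal machine $U$, so it is a lower bound on the class
\[
\TT=\bigcap_U\,\{A\mid A\ptt R_{K_U}\}.
\]
Intersecting over $U$ was proposed in~\cite{ABK}. The machine does matter:
Milovanov showed that the halting problem is in $\mathrm{P}^{R_{K_U}}$ for one
$U$~\cite{MilA} and not for another~\cite{MilB}.

It was conjectured in~\cite{BFKL} that no decidable set outside $\BPP$ is
reducible in this way. Hirahara~\cite{HirA} showed that the exponential-time
hierarchy reduces non-adaptively to the random strings in exponential time,
which refutes the conjecture unless that hierarchy collapses. Milovanov and
McLellan~\cite{MM} gave quasi-polynomial-time truth-table reductions for
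oblivious $\NP$. These results leave open whether $\NP\subseteq\TT$.

In the other direction, the analogue of $\TT$ for prefix-free complexity is
contained in $\PSPACE$, by work of Allender, Friedman and Gasarch~\cite{AFG}
and of Cai et al.~\cite{CDELM}. The same bound for the decidable sets in $\TT$
was conjectured in~\cite{AFG}. Hirahara and Kawamura~\cite{HK} proved it for
reductions whose minimum query length tends to infinity.

We characterize $\TT$, without any assumption. For decidable sets the answer is
\[
\REC\cap\TT=\REC\cap\PSPACE/\poly.
\]
Since this class contains every decidable tally set, both conjectures are
false for $\TT$.

The proof has three parts. First, we store advice in the strings of
logarithmic length. We use density thresholds, as in Kummer's proof that $R_K$
is truth-table complete~\cite{Kum}. To make the decoding efficient, each group
of lengths records where to look in the next group.

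Second, we store the values of quantified Boolean formulas in small blocks of
strings. The universal machine can forge whatever we write, and it can write
more than we can by an arbitrary constant factor. We give a protocol in which
maintaining a false value is more expensive still. List decoding, which we
use to read the blocks, also plays a role in~\cite{ABKMR,HirB}. We assign
blocks to inputs by on-line matching in dispersers, a technique
from~\cite{BMVZ,Teu,Zim}.

Third, we prove the converse. It builds on the games of Muchnik and
Positselsky~\cite{MP} and of~\cite{AFG}, and on the idea of~\cite{CDELM} of
playing on several machines with a range of budgets. Those arguments use the
Kraft inequality, which fails for plain complexity. We replace it by a
potential function that keeps adjusting the price of each length.

Our results are the following.
\begin{itemize}
\item $\PSPACE\ptt R_K$ for every universal machine
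(Corollary~\ref{c-pspace}).
\item The same holds for every set in $\PSPACE/\poly$ whose restriction to
lengths at most $n$ has a computable approximation with $O(\log n)$ changes
(Theorem~\ref{t-lower}). Some of these sets are undecidable.
\item No other set is in $\TT$ (Theorem~\ref{t-main}).
\end{itemize}

\section{Preliminaries}

For a machine $M$ let $K_M(x)$ be the least length of a $p$ with $M(p)=x$. A
machine $U$ is \emph{universal} if $K_U\le K_M+O(1)$ for every $M$. Let
$R_{K_U}=\{x\mid K_U(x)\ge|x|\}$. Until Section~\ref{s-upper} we fix an
arbitrary universal $U$ and drop the subscript. Constants, including degrees
of polynomials, may depend on $U$. We write $A^{=n}$ and $A^{\le n}$ for the
members of $A$ of length $n$ and of length at most $n$. We write $A\ptt B$ if
a deterministic polynomial-time machine decides $A$ with non-adaptive queries
to $B$. $\REC$ is the class of decidable sets. Logarithms are binary.

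\begin{definition}
A set $A$ is \emph{log-approximable} if there is a total computable function
$G$ with $G(n,s)\subseteq\zo^{\le n}$ such that, for $n\ge2$, we have
$G(n,s)=A^{\le n}$ for all large $s$, and $G(n,s+1)\ne G(n,s)$ for only
$O(\log n)$ values of $s$.
\end{definition}

Every decidable set is log-approximable. The next two facts are standard.

\begin{proposition}\label{p-density}
There is a power $\delta$ of $1/2$ with $|R_K^{=m}|\ge2\delta\cdot2^m$ for all
$m$.
\end{proposition}
\begin{proof}
Let $K(y)\le|y|+d$ for all $y$. There are fewer than $2^m$ programs shorter
than $m$, so $R_K^{=m}\neq\emptyset$. For $m>d$, at least $2^{m-d-1}$ of them
print strings of length $m-d-1$. Take $\delta=2^{-d-2}$.
\end{proof}

\begin{proposition}\label{p-mark}
Suppose an algorithm, given $c\ge1$, enumerates a set $M_c$ with
$|M_c^{=m}|\le2^{m-c}$ for all $m$. Then $M_c\cap R_K=\emptyset$ for all large
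$c$.
\end{proposition}
\begin{proof}
Describe $y\in M_c^{=m}$ by a self-delimiting code of $c$ followed by its
index in $M_c^{=m}$, written with exactly $m-c$ bits. This gives
$K(y)\le m-c+2\log c+O(1)$.
\end{proof}

We apply this to \emph{marking procedures}. Such a procedure has a parameter
$c$. It enumerates the complement of $R_K$, and the strings that appear become
\emph{marked}. It may also mark strings itself, at most a $2^{-c}$ fraction of
each length. Call $c$ \emph{good} if the strings that are eventually marked
are exactly the non-random ones. By Proposition~\ref{p-mark}, all large $c$
are good.

We use two published constructions.

\begin{theorem}[\cite{GS}]\label{t-gs}
Let $F$ be a finite field and $\Lambda\le|F|$. Given $k$ distinct points of
$F^2$ and $s>\sqrt{\Lambda k}$, one can list all polynomials of degree less
than $\Lambda$ that pass through at least $s$ of the points, in deterministic
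time polynomial in $|F|$.
\end{theorem}

\begin{theorem}[\cite{TUZ}]\label{t-tuz}
Fix $\gamma>0$. For all $k\le n$ there is a bipartite graph with sides
$\zo^n$ and $\zo^r$, where $r\ge k-O(\log n)$, in which any $2^k$ left
vertices have at least $(1-\gamma)2^r$ neighbors. Given $k$ and a left vertex,
its neighbors can be listed in time polynomial in $n$.
\end{theorem}

By truncating the right vertices, or extending them in all possible ways, we
may prescribe any $r\le k+O(\log n)$ in Theorem~\ref{t-tuz}.

\section{Reading advice from $R_K$}

We begin with single bits.

\begin{lemma}\label{l-bits}
For every computably enumerable $E\subseteq\N$, one can decide whether
$t\in E$ in time $2^{O(t+1)}$ from $R_K^{\le O(t+1)}$.
\end{lemma}
\begin{proof}
We describe a marking procedure. Let $C=2^c$ and let $T$ be a power of two
with $T\ge C(1+\log T)+1$. Split the lengths $m\ge c$ into consecutive groups
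of $T^C$ lengths, numbered $t=0,1,\dots$. View each group as the leaves of a
complete $T$-ary tree of depth $C$. A node at depth $d$ is \emph{full} if, at
every length below it, at least a $d/C$ fraction of the strings is marked.
Roots are full, and full nodes stay full.

Tree $t$ has a pointer $u_t$, which starts at the root and only moves to full
children. Record its position in $C(1+\log T)$ bits. For each depth, one bit
says whether that step has been made, and $\log T$ bits, zero until then, name
the child. Let $b_t\in\zo^T$ consist of the record of $u_{t+1}$, one bit
saying whether $t$ has appeared in $E$, and zeros. Bits of $b_t$ only change
from 0 to 1.

By dovetailing, we keep applying the following rules to every $t$ for which
$u_t$ is not a leaf and to every $i\le T$.
\begin{enumerate}
\item If $b_t(i)=0$ and the $i$th child of $u_t$ is full, move $u_t$ to that
child.
\item If $b_t(i)=1$ and the $i$th child of $u_t$ is not full, make it full by
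marking at most $2^m/C$ strings at each length $m$ below it.
\end{enumerate}
Rule 2 can be carried out because $u_t$ is full. Once it is applied to a node,
that node stays full and the pointer never enters it. So we mark at each
length at most once, and the bound on marks holds.

Fix a good $c$. No leaf is ever full, since every length has a random string.
Each $u_t$ and $b_t$ reaches a final value, and then $b_t(i)=1$ exactly when
the $i$th child of $u_t$ is eventually full. Thus, knowing the final $u_t$, we
find the final $b_t$ by counting the random strings at the lengths of group
$t$. This tells us whether $t\in E$, and it gives the final $u_{t+1}$. The
final $u_0$ is a constant, which we build into the algorithm.
\end{proof}

For longer messages we need a code. Let $q$ and $\Lambda$ be powers of two,
and let $F$ be a finite field of characteristic two with
$|F|\ge16q\Lambda/\delta^2$. A \emph{board} is the set of all extensions of
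some string by $3\log|F|$ bits, identified with $F^3$. It is \emph{alive} if
at least a $\delta$ fraction of it is unmarked. For $u\in\zo^\Lambda$ let
$p_u$ be the polynomial whose coefficients are the bits of $u$, and put
\[
\mathrm{code}_q(u)=\{(\alpha,a,b)\in F^3\mid a\,p_u(\alpha)+b
\text{ begins with $\log q$ zeros}\}.
\]
This is a $1/q$ fraction of the board. To \emph{post} $u$ is to mark this set.
The message $u$ is \emph{visible} if the whole set is marked, whether or not
we posted it.

\begin{lemma}\label{l-code}
On a live board at most $2q/\delta$ messages are visible. They can be listed
from the marks in time polynomial in $|F|$.
\end{lemma}
\begin{proof}
Suppose $k\ge1$ messages are visible, and let $Z$ be the number of their codes
that contain a random $(\alpha,a,b)$. The mean of $Z$ is $k/q$. For $v\ne v'$
the values $av+b$ and $av'+b$ are independent, and two of our polynomials
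agree in fewer than $\Lambda$ places. So the variance is at most
$k/q+k^2\Lambda/(q|F|)$. By Chebyshev's inequality,
\[
\delta\le\Pr[Z=0]\le q/k+q\Lambda/|F|\le q/k+\delta/2,
\]
and $k\le2q/\delta$.

Let $s$ be the number of $\alpha$ for which at least a $\delta/2$ fraction of
$\{\alpha\}\times F^2$ is unmarked. Then $s\ge\delta|F|/2\ge8q\Lambda/\delta$.
For each such $\alpha$, collect the points $(\alpha,v)$ such that
$(\alpha,a,b)$ is marked whenever $av+b$ begins with $\log q$ zeros. By
Chebyshev's inequality again, there are at most $2q/\delta$ of them for each
$\alpha$. If $u$ is visible, $p_u$ passes through $s$ collected points. As
$s^2>\Lambda\cdot2qs/\delta$, Theorem~\ref{t-gs} lists all such polynomials,
and we test each one.
\end{proof}

\begin{theorem}\label{t-advice}
Let $g:\N\to\zo^*$ be partial computable with $|g(t)|\le2^t$ on its domain. In
time $2^{O(t+1)}$ and from $R_K^{\le O(t+1)}$, one can decide whether $g(t)$
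is defined and, if it is, compute it.
\end{theorem}
\begin{proof}
For each $t$ take $q=2^c$, $\Lambda=2^{t+1}$ and $|F|=16q\Lambda/\delta^2$.
Let board $t$ consist of all strings of length $3\log|F|$. These lengths are
distinct. When $g(t)$ converges, post $u_t=g(t)10\cdots0$ on board $t$. This
is a marking procedure; fix a good $c$.

All boards stay alive by Proposition~\ref{p-density}, so each shows at most
$C=2q/\delta$ messages. Let $E$ contain $Ct+i$, for $0\le i<C$, if $g(t)$ is
defined and more than $i$ messages lexicographically at most $u_t$ become
visible on board $t$. This set is computably enumerable. Using
Lemma~\ref{l-bits} we learn whether $g(t)$ is defined, and the position of
$u_t$ among the visible messages. Lemma~\ref{l-code} lists those messages.
\end{proof}

\section{PSPACE truth-table reduces to $R_K$}

A \emph{sentence} is a closed quantified Boolean formula in prenex form. Its
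\emph{rank} is its number of quantifiers. A sentence of positive rank has two
\emph{children}, obtained by setting the first variable to 0 and to 1. We use
an encoding in which children are no longer than their parent.

A \emph{valuation} maps a finite set of sentences to $\zo$. It is
\emph{consistent} if it is correct on sentences of rank 0 and, whenever it is
defined on a sentence and both children, the three values obey the first
quantifier. An \emph{error} is a sentence that receives the wrong value. If a
consistent valuation is defined on both children of an error, one of them is
also an error.

The next lemma shows that defending a false value against $W$ questions can
require any constant multiple of $W$ answers, with $W$ polynomial.

\begin{lemma}\label{l-count}
Let $n,B\ge1$ be integers, $W=(2n)^B$, and $\phi$ a sentence of length at most
$n$. Let $\sigma_1,\dots,\sigma_W$ be consistent valuations that err on
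$\phi$. Suppose $\sigma_t$ is defined on $X_t$, where $X_1=\{\phi\}$ and
$X_{t+1}$ is obtained from $X_t$ by adding, for each $i\le t$, the children of
one error of least rank of $\sigma_t|X_i$. Then there are at least $BW/6$
distinct pairs $(i,\sigma_t|X_i)$ with $1\le i\le t\le W$.
\end{lemma}
\begin{proof}
Say that $i\le t$ is \emph{new at $t$} if $\sigma_t|X_i\ne\sigma_s|X_i$ for
all $s$ with $i\le s<t$. Let $\nu_t$ be the number of such $i$. The number of
distinct pairs is $\sum_t\nu_t$. The $X_i$ are nested, so if $i$ is new at $t$
then so are $i+1,\dots,t$, and $\nu_t\ge t-i+1$.

We claim that every integer interval $[a,t]\subseteq[1,W]$ splits into at most
$n$ pieces $[i,s]$, each of size at most $\nu_s$. Start with $i=a$. Take the
least $s\in[i,t]$ with $\sigma_s|X_i=\sigma_t|X_i$. Then $i$ is new at $s$, so
$[i,s]$ is a valid piece. If $s<t$, continue from $s+1$. The set $X_{s+1}$
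contains the children of an error of least rank of $\sigma_t|X_i$, so
$\sigma_t|X_{s+1}$ has an error of smaller rank. Ranks of errors lie between 1
and $n$, which proves the claim.

For each $b=1,\dots,B$, cut $[1,W]$ into intervals of size $(2n)^b$, split
each as in the claim, and keep the pieces of size at least $(2n)^{b-1}$. They
cover at least half of each interval. So the kept pieces, over all $b$, have
total size at least $BW/2$.

Now fix $s$. For each $b$ at most one kept piece ends at $s$. If there are
any, let $b^*$ be the largest such $b$. That piece has size between
$(2n)^{b^*-1}$ and $\nu_s$. The others have total size at most
$\sum_{b<b^*}(2n)^b\le2(2n)^{b^*-1}\le2\nu_s$. Hence $BW/2\le3\sum_s\nu_s$.
\end{proof}

\begin{lemma}\label{l-board}
Uniformly in $c$ and in a power of two $n$, there are a board size, a
procedure for tending one board, and a decoder, with the following properties.
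\begin{enumerate}
\item For fixed $c$, the board size and the decoding time are polynomial in
$n$.
\item The procedure marks at most a $2^{-c}$ fraction of the board, whatever
other marks appear. At some time it may be handed one sentence $\phi$ of
length at most $n$.
\item If the board stays alive, the decoder, given the final marks, outputs a
list of sentences with their correct values. The list includes $\phi$ if
$\phi$ was handed to the procedure.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\varepsilon=2^{-c}$ and
\[
B=\frac{256}{(\varepsilon\delta)^2},\quad W=(2n)^B,\quad
q_1=\frac{2W}{\varepsilon},\quad H=\frac{2q_1}{\delta},\quad
q_2=\frac{4H}{\varepsilon}.
\]
All sentences below have length at most $n$. A \emph{question} is a pair
$(i,X)$, where $1\le i\le W$ and $X$ is a set of at most $W^2$ sentences. An
\emph{answer} is a pair $(i,\tau)$, where $0\le i\le W$ and $\tau$ is a
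valuation of at most $HW^2$ sentences. Give these canonical encodings of a
common length $\Lambda$, a power of two polynomial in $n$, and ignore all
other messages. Take $|F|=16q_2\Lambda/\delta^2$. Questions use
$\mathrm{code}_{q_1}$ and answers use $\mathrm{code}_{q_2}$. By
Lemma~\ref{l-code}, a live board shows at most $H$ questions and at most
$2q_2/\delta=BW/8$ answers.

Let $Y$ be the union of the sets in the visible questions. A consistent
valuation $\sigma$ with domain $Y$ is \emph{acceptable} if $(0,\sigma)$ is
visible and $(i,\sigma|X)$ is visible for every visible question $(i,X)$. The
decoder finds the acceptable valuations among the visible answers. It outputs
the sentences of $Y$ on which they all agree, with the agreed values.

The procedure does two things in parallel, and stops if the board dies.
\begin{enumerate}
\item[(a)] For each question $(i,X)$ that becomes visible, it posts two
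answers: $i$ with the true valuation of $X$, and $0$ with the true valuation
of the current $Y$.
\item[(b)] When handed $\phi$, it does the following for $t=1,\dots,W$. It
posts $(t,X_t)$, with $X_t$ as in Lemma~\ref{l-count}, and waits until some
acceptable valuation $\sigma_t$ errs on $\phi$.
\end{enumerate}
Note that $|X_t|\le1+t(t-1)\le W^2$. The fraction of the board that the
procedure marks is at most $2H/q_2+W/q_1=\varepsilon$.

Suppose the board stays alive. If the final $Y$ is nonempty, its true
valuation is acceptable in the end, by (a). So the decoder outputs no wrong
value. If (b) found all of $\sigma_1,\dots,\sigma_W$, then by
Lemma~\ref{l-count} at least $BW/6>BW/8$ answers would be visible. So (b), if
started, waits forever at some $t$. Then $\phi\in Y$ and in the end no
acceptable valuation errs on $\phi$, so the decoder outputs $\phi$.
\end{proof}

It remains to give every input a live board that a reduction can find.

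\begin{theorem}\label{t-eval}
Let $h$ be a partial computable function from strings to sentences with
$|h(z)|\le|z|$ on its domain. There is a polynomial-time algorithm with
non-adaptive access to $R_K$ that, on input $z$, outputs a list of sentences
with their correct values. The list includes $h(z)$ whenever $h(z)$ is
defined.
\end{theorem}
\begin{proof}
We describe a marking procedure. An input $z$ belongs to the least $j\ge0$
with $|z|<n=2^{2^j}$, and we identify it with $z10\cdots0\in\zo^n$. Note that
$n\le\max(2,|z|^2)$.

Fix $j$, and let $2^b$ be the board size of Lemma~\ref{l-board}. Let $m_0$ be
the least odd multiple of $2^j$ with $2^{m_0-b}\ge4n^2/\delta$. Put
$k_i=i2^{j+1}$ and $I=\lfloor n/2^{j+1}\rfloor$. For $0\le i\le I$,
\emph{level} $i$ consists of the strings of length $m_0+k_i$, divided into
\[
M_i=2^{m_0+k_i-b}\ge(4/\delta)\,2^{k_{i+1}}
\]
boards. These lengths are odd multiples of $2^j$, so different $j$ use
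different lengths. We tend all boards as in Lemma~\ref{l-board}, and so mark at
most a $2^{-c}$ fraction of each length.

Since $\log M_i=k_i+O(\log n)$, Theorem~\ref{t-tuz} with $k=k_i$ and
$\gamma=\delta/2$ gives a graph between $\zo^n$ and the boards of level $i$.
When $h(z)$ converges, $z$ enters level $I$. In each level, $z$ takes a
neighboring board that is alive and has never been taken, and hands it $h(z)$.
If that board dies, $z$ tries again. If no such board exists, $z$ leaves for
the next lower level.

Fix a good $c$. By Proposition~\ref{p-density} and averaging, at least a
$\delta$ fraction of the boards of each level never dies. We show by downward
induction that fewer than $2^{k_i}$ inputs leave level $i$. At most
$2^{k_{i+1}}$ inputs enter it, by induction or because $k_{I+1}>n$. Suppose
$2^{k_i}$ inputs leave. Their neighbors include at least
$\delta M_i/2>2^{k_{i+1}}$ boards that never die, and all of these must have
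been taken. But an input takes at most one board that never dies. This is a
contradiction.

In particular no input leaves level 0. So if $h(z)$ is defined, it is handed
to a neighbor of $z$ that never dies. The algorithm queries all strings of all
boards adjacent to $z$, in all levels. It decodes the live boards and joins
the lists.
\end{proof}

Let $h$ be the identity on sentences. Since the set of true sentences is
$\PSPACE$-complete, we obtain the following.

\begin{corollary}\label{c-pspace}
$\PSPACE\ptt R_K$.
\end{corollary}

Because $h$ need not be efficient, we can also evaluate sentences that depend
on advice we have not yet read.

\begin{theorem}\label{t-lower}
If $A\in\PSPACE/\poly$ is log-approximable, then $A\ptt R_K$.
\end{theorem}
\begin{proof}
There are a polynomial-time map $(x,\alpha)\mapsto\phi_{x,\alpha}$ into
sentences and an integer $C$ with the following property. Say that $\alpha$
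\emph{describes} $S\subseteq\zo^{\le n}$ if $|\alpha|\le n^C$ and $S$ consists
of the $x\in\zo^{\le n}$ for which $\phi_{x,\alpha}$ is true. Then $A^{\le n}$
has a description for every $n\ge2$.

Let $G$ approximate $A$, and let $n_j=2^{2^j}$. Enlarge $C$ so that
$G(n_j,\cdot)$ changes fewer than $C2^j$ times. For $0\le v<C2^j$, let
$g(C2^j+v)$ be the first description of the value of $G(n_j,\cdot)$ after $v$
changes. It is undefined if there is no such value or no description. Then $g$
is partial computable and $|g(t)|\le2^t$. For the largest
$t\in[C2^j,C2^{j+1})$ in its domain, $g(t)$ describes $A^{\le n_j}$.

Given $x$, take the least $j$ with $|x|\le n_j$. For $t\in[C2^j,C2^{j+1})$ let
$z_{x,t}$ encode $(x,t)$, padded to a large enough polynomial length, and put
$h(z_{x,t})=\phi_{x,g(t)}$. For all these $t$ at once, run
Theorem~\ref{t-advice} on $t$ and Theorem~\ref{t-eval} on $z_{x,t}$. This takes
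polynomial time because $t=O(\log n_j)$, and the queries depend only on $x$.
Find the largest $t$ for which $g(t)$ is defined, and look up
$\phi_{x,g(t)}$ in the list for $z_{x,t}$.
\end{proof}

\section{No other set reduces for every machine}\label{s-upper}

We now prove the converse of Theorem~\ref{t-lower}. Fix $A\in\TT$ and a
universal machine $V$. Since $A\ptt R_{K_V}$, there is a computable sequence
$A_s$ converging pointwise to $A$. We build two universal machines and try to
make each pair of reductions to their random strings disagree. Some attempt
must fail, and its failure will yield the two properties of $A$.

\paragraph{The machines.}
The set $N=\{y\mid K_V(y)+15<|y|\}$ is infinite and computably enumerable, and
$|N^{=m}|\le2^{m-15}$. We will enumerate sets $B_0,B_1$ with
$|B_k^{=m}|\le2^{m-2}$. Let $U_k(0^{15}p)=V(p)$. Let $U_k(1p)$ be the $p$th
string of length $|p|+2$ to enter $B_k$, reading $p$ as a number from 1 to
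$2^{|p|}$. Elsewhere $U_k$ is undefined. Then $U_k$ is universal, and its
non-random strings are exactly $N\cup B_k$.

\paragraph{Prices.}
During the construction, all symbols refer to current values. For $j\ge7$,
\emph{block} $j$ consists of the lengths $2^j\le m<2^{j+1}$. It has a rational
multiplier $g_j$, which starts at 1 and never decreases. Define
\[
S_m=2^{m-3}+256\,|N^{=m}|-|B_0^{=m}|-|B_1^{=m}|,\qquad
\lambda_j=2^{-j}g_j\prod_{m\text{ in block }j}\frac{2^{m-3}}{S_m}.
\]
Initially $\sum_j\lambda_j=1/64$. We will maintain the invariant
\begin{equation}\label{e-inv}
S_m>0\text{ for all }m,\qquad\sum_j\lambda_j\le1.
\end{equation}
We always have $2^{m-3}+256|N^{=m}|\le1.1\cdot2^{m-3}$, so (\ref{e-inv}) gives
the promised bound on $|B_k^{=m}|$. Each factor of the product is then at
least $1/1.1$. Hence $\lambda_j\ge2^{-j}1.1^{-2^j}g_j$, and also
$\lambda_j\ge m^{-1}1.1^{-m}2^{m-3}/S_m$ for $m$ in block $j$. As $j\ge7$,
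(\ref{e-inv}) implies
\begin{equation}\label{e-bounds}
S_m\ge2^{3m/4},\qquad2^{-2^j/4}\le\lambda_j\le1,\qquad g_j\le2^{2^j/4}.
\end{equation}

The \emph{price} of a string $y$ of length $m$ in block $j$ is
$\lambda_j/S_m$. When we put $y$ into $B_0$ or $B_1$, $\lambda_j$ increases by
$\lambda_j/(S_m-1)$; call this amount a \emph{loss}. When $y$ enters $N$,
$\lambda_j$ decreases by $256\lambda_j/(S_m+256)$; call this amount a
\emph{gain}. Both are at least the price of $y$.

\begin{lemma}\label{l-gain}
Consider a period in which $g_j$ is constant. Let $\lambda_j$ and $S_m>0$
denote the values at its start. Suppose that the sum of $1/S_{|y|}$ over our
insertions in block $j$ is $\rho\le1/2$. Then the $S_m$ of this block stay
positive, and its losses total at most $2\rho\lambda_j$. If moreover
$\sum1/S_{|y|}=\rho'$ for some of the strings of the block that enter $N$,
then its gains total at least $\frac12\lambda_j\min(256\rho',1)$.
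\end{lemma}
\begin{proof}
Suppose that at length $m$ we make $b_m$ insertions and $a_m$ strings enter
$N$. Then $b_m\le S_m/2$. Entries into $N$ only decrease later losses, so the
total loss is at most what it would be without them, namely
\[
\lambda_j\Big(\prod_m(1-b_m/S_m)^{-1}-1\Big)\le
\frac{\lambda_j\rho}{1-\rho}\le2\rho\lambda_j.
\]
Our insertions only increase later gains, so the total gain is at least
\[
\lambda_j\Big(1-\prod_m(1+256a_m/S_m)^{-1}\Big)\ge
\lambda_j\frac{256\rho'}{1+256\rho'}.\qedhere
\]
\end{proof}

\paragraph{Games.}
A game is given by a finite set $Q$ with positive prices, an initial subset,
and a Boolean function $f$ on subsets of $Q$. Two players take turns forever.
In each turn a player adds zero or more elements and pays for them. The
outcome is the value of $f$ on the final subset. We say that $v$ can be
\emph{forced with $(a,b)$} if a player spending at most $a$ can guarantee the
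outcome $v$ against an opponent spending at most $b$.

Either $v$ can be forced with $(a,b)$ or $1-v$ can be forced with $(b,a)$, and
not both, regardless of who starts. To see this, consider the finite game in
which the player who dislikes the current value must change it within budget
or lose. Its winner also wins the infinite game, by waiting while the value is
favorable and treating the opponent's accumulated additions as one move. The
finite game has at most $|Q|$ moves. So for polynomial-time $f$ and rational
prices and budgets, the winner can be found in polynomial space.

\paragraph{Requirements.}
Requirement $e$ deals with the $e$th pair $(\Phi_0,\Phi_1)$ of clocked
polynomial-time truth-table reductions. Let $p$ be an increasing polynomial
bounding their combined running time. Each time the requirement is started, it
receives a number $J\ge7$ above all blocks owned so far by any requirement.
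Put
\[
\ell=2^J,\qquad\theta=8^{-\ell},\qquad
j(n)=\min\{j\ge J+2\mid p(n)\le2^{2^j/4}\}.
\]
For fixed $J$ we have $2^{j(n)}=O(\log n)$. The requirement runs in phases
$n=1,2,\dots$. In phase $n$ it \emph{owns} blocks $J$ through $j(n)+p(n)$ and
considers the inputs $x$ with $|x|\le n$.

Let $Q(x)$ be the set of queries of length at least $\ell$ that $\Phi_0$ or
$\Phi_1$ makes on $x$. They lie in owned blocks. Such a query is \emph{short}
if its block is at most $j(|x|)$, and \emph{long} otherwise. Put
\[
\mu(x)=\theta\min\{\lambda_i\mid J\le i\le j(|x|)\}\le\theta.
\]
With $j=j(|x|)$ we have $2^j\ge4\ell$, so (\ref{e-bounds}) gives
\begin{equation}\label{e-long}
\sum_{y\text{ long}}1/S_{|y|}\le2^{2^j/4}\,2^{-3\cdot2^j/2}
=2^{-2^j}\,2^{-2^j/4}\le\mu(x)/2.
\end{equation}
In particular the long queries have total price at most $\mu(x)/2$.

\emph{Game $k$ on $x$}, for $k=0,1$, is played on $Q(x)$ at the current
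prices, starting from $Q(x)\cap(N\cup B_k)$. Its function is the output of
$\Phi_k$ on $x$ when the non-random strings are taken to be the given subset
together with the current members of $N\cup B_k$ shorter than $\ell$. Its
value on the initial subset is the \emph{current output} of $\Phi_k$.

An \emph{attack} on $x$ consists of a bit $v$ and a number
$\beta\in\{\mu(x),\mu(x)/2,\mu(x)/4,\dots\}$ such that $v$ can be forced in
game 0 and $1-v$ in game 1, both with $(16\beta,\beta)$. For small $\beta$
nobody can afford a move, so it is decidable whether an attack exists.

\begin{lemma}\label{l-robust}
Suppose there is no attack on $x$, and let $\mu=\mu(x)$. Then the two current
outputs are the same bit $v$. Modify game 0 as follows. Add to the initial
subset all long queries, and short queries of total price at most $\mu/2$.
Then multiply the remaining prices by factors between $1/2$ and $2$. In the
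modified game, $v$ can be forced with $(\beta,\beta)$ for every
$\beta\in[2\mu,4\mu]$.
\end{lemma}
\begin{proof}
Different outputs would give an attack with small $\beta$. We show that $v$
can be forced in both games with $(\beta,16\beta)$ for every
$\beta=\mu2^{-r}$, $r\ge0$. This is clear for small $\beta$. If it holds for
$\beta/2$, then $v$ can be forced in both games with $(16\beta,\beta)$. If it
then failed for $\beta$ in one game, $1-v$ could be forced there with
$(16\beta,\beta)$, and we would have an attack.

In the modified game, follow the strategy for $(\mu,16\mu)$, presenting the
added strings as the opponent's first move. At the old prices the opponent
spends at most $\mu+2\beta\le9\mu$. At the new prices we spend at most
$2\mu\le\beta$.
\end{proof}

\paragraph{The construction.}
At stage $s$, one more string enters $N$. Then requirements $0,\dots,s$ act in
this order, each being started first if it is not running. A requirement in
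phase $n$ performs the first of the following cases that applies, if any.
\begin{enumerate}
\item A fight on $x$ with parameter $\beta$ is in progress. If a string
shorter than $\ell$ has entered $N$, $B_0$ or $B_1$ since the fight began, the
fight ends as \emph{aborted}. Otherwise, if the strings of $Q(x)$ that have
entered $N$ since it began cost more than $\beta$ in total, it ends as
\emph{completed}. Otherwise regard those strings as the opponent's moves, and
make the next move in both games. Strings added in game $k$ are put into
$B_k$.
\item There is an attack on some $x$ with $|x|\le n$. Choose one and begin a
\emph{fight}, using its two forcing strategies. The two games, including their
prices, stay fixed throughout the fight.
\item Both current outputs equal $A_s(x)$ for all $|x|\le n$. Then the phase
\emph{ends}. Let $D$ be the total gain in the owned blocks during the phase.
If some owned block $i$ has $\theta\lambda_i\le100D$, \emph{raise} the least
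such block: multiply $g_i$ by $1+\theta/200$. In either case, begin phase
$n+1$ and cancel all requirements with larger index.
\end{enumerate}
At any time the running requirements own disjoint sets of blocks. The raises
will serve to count the changes in an approximation of $A$.

\begin{lemma}
The invariant (\ref{e-inv}) always holds.
\end{lemma}
\begin{proof}
We use induction on time, so (\ref{e-bounds}) and (\ref{e-long}) hold at the
start of every fight so far. In a fight we spend at most $32\beta$. In the
notation of Lemma~\ref{l-gain}, $\rho\le32\beta/\lambda_i\le32\theta$ in each
block $i\le j(|x|)$, and $\rho\le\theta$ in the higher blocks by
(\ref{e-long}). So the $S_m$ stay positive, and the fight loses at most
$64\beta$.

Suppose the fight is completed. Let $\rho'_i$ be the sum of $1/S_{|y|}$ over
the strings of $Q(x)$ in block $i$ that entered $N$ during it. Then
$\sum_i\rho'_i\lambda_i>\beta$. If $256\rho'_i\le1$ for all $i$, the gain
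during the fight is at least $128\beta$. If $256\rho'_i>1$ for some $i$, then
$i\le j(|x|)$ by (\ref{e-long}), and the gain is at least
$\lambda_i/2\ge\beta/(2\theta)\ge128\beta$.

Thus the completed fights of a phase lose at most half of what the phase has
gained. A raise adds $\theta\lambda_i/200\le D/2$ to $\sum_j\lambda_j$, which
the other half covers. Each start of a requirement has at most $3\cdot2^\ell$
aborted fights and at most one unfinished fight, each losing at most
$64\theta$. Different starts have different $\ell\ge128$. Therefore
\[
\sum_j\lambda_j\le\frac1{64}+\sum_{\ell\ge128}4\cdot2^\ell\cdot64\cdot8^{-\ell}<1.
\qedhere
\]
\end{proof}

So $U_0$ and $U_1$ are as promised.

\begin{lemma}
Some requirement ends infinitely many phases.
\end{lemma}
\begin{proof}
Suppose not. Then each requirement eventually stays in one phase forever.
Since $A\in\TT$, some pair $(\Phi_0,\Phi_1)$ reduces $A$ to $R_{K_{U_0}}$ and
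$R_{K_{U_1}}$, respectively. Let $n$ be the last phase of its requirement. A
fight that never ends would make the two reductions disagree, so every fight
of this phase ends. Each one ends because a string from a fixed finite set has
entered $N$, $B_0$ or $B_1$, so there are finitely many. Hence at late stages
cases 1 and 2 do not apply. At late stages the current outputs and $A_s$ also
equal $A$ on $\zo^{\le n}$. So the phase ends, a contradiction.
\end{proof}

Fix the least such requirement. It is cancelled finitely often, and we
consider its last start. Now $J$, $\ell$ and $\theta$ are constants. At the
end of phase $r$, by which we mean just before the raise,
Lemma~\ref{l-robust} applies to all $|x|\le r$. For fixed $n$ and large $r$,
the outputs at that moment agree with $A$ on $\zo^{\le n}$.

\begin{lemma}\label{l-pspace}
$A\in\PSPACE/\poly$.
\end{lemma}
\begin{proof}
Given $n$, consider the end of such a late phase. Let $j=j(n)$, and let $\mu$
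be the common value of $\mu(x)$ for $|x|=n$. The advice consists of
\begin{itemize}
\item the current members of $N\cup B_0$ of length less than $2^{j+1}$,
\item the prices of the lengths in blocks $J,\dots,j$, rounded to powers of
two, and
\item a power of two $\beta\in[2\mu,4\mu]$.
\end{itemize}
By (\ref{e-bounds}) and $2^j=O(\log n)$, it has polynomial length. On input
$x$, solve game 0 with all long queries added, the rounded prices, and budgets
$(\beta,\beta)$. This takes polynomial space. By Lemma~\ref{l-robust}, the
unique value that can be forced is $A(x)$.
\end{proof}

\begin{lemma}\label{l-approx}
$A$ is log-approximable.
\end{lemma}
\begin{proof}
Choose $r_0$ so that from phase $r_0$ on no string shorter than $\ell$ is
enumerated. Let $G(n,s)$ be the set of $x\in\zo^{\le n}$ with output 1 at the
end of phase $r_0+n+s$. This is computable and converges to $A^{\le n}$.

We claim that if a phase $r>r_0+n$ raises no block $i\le j(n)$, then every
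$x\in\zo^{\le n}$ has the same output at the ends of phases $r-1$ and $r$.
This suffices. Indeed, by (\ref{e-bounds}) our requirement raises block $i$
only $O(2^i)$ times, so $G(n,\cdot)$ changes $O(2^{j(n)})=O(\log n)$ times.

To prove the claim, use unprimed symbols for the end of phase $r-1$ and primed
symbols for the end of phase $r$. The gain $D$ of phase $r$ satisfies
$D<\theta\lambda'_i/100$ for $J\le i\le j(n)$. In particular
$D<\mu'(x)/100$. All fights of the phase were completed, so its gains and
losses total at most $3D/2$. Hence, for these $i$, the total variation of
$\ln\lambda_i$ during the phase is less than $\theta$. Enumerating a string of
length $m$ in block $i$ changes $\ln S_m$ and $\ln\lambda_i$ by opposite
amounts, so $\ln S_m$ also varies by less than $\theta$. Even counting the
raise after phase $r-1$, the numbers $\lambda_i$ and the prices in these
blocks stay within a factor $e^{3\theta}<1.1$ of their unprimed values. So
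$\mu'(x)$ is within this factor of $\mu(x)$.

Each short query that entered $N\cup B_0$ during the phase caused a gain or
loss of at least its price at that time. At the unprimed prices these queries
therefore cost at most $1.1\cdot3D/2<\mu(x)/2$. Take game 0 on $x$ at the end
of phase $r$ and add all long queries. The result is a modification, in the
sense of Lemma~\ref{l-robust}, of game 0 at the end of either phase. The
budget $\beta=3\mu(x)$ is allowed in both cases. So both outputs can be forced
with $(\beta,\beta)$ in the same game, and they are equal.
\end{proof}

Theorem~\ref{t-lower} and Lemmas~\ref{l-pspace} and~\ref{l-approx} together
give our main result.

\begin{theorem}\label{t-main}
A set $A$ satisfies $A\ptt R_{K_U}$ for every universal machine $U$ if and
only if $A$ is in $\PSPACE/\poly$ and is log-approximable. In particular,
$\REC\cap\TT=\REC\cap\PSPACE/\poly$.
\end{theorem}

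\begin{corollary}
For every computable time bound $t$, the class $\TT$ contains a decidable set
outside $\mathrm{DTIME}(t)$. It also contains an undecidable set. It does not
contain $\EXPSPACE$.
\end{corollary}
\begin{proof}
Tally sets are in $\mathrm{P}/\poly$, and diagonalization gives a decidable
tally set outside $\mathrm{DTIME}(t)$. The undecidable tally set
$\{0^{2^i}\mid\text{the $i$th program halts}\}$ is log-approximable by its
enumeration. Finally, sets in $\PSPACE/\poly$ have circuits with polynomially
many wires and oracle gates for true sentences. For large $n$, one can find in
exponential space the first function on $n$ bits that has no such circuit with
$2^{n/3}$ wires.
\end{proof}

\section{Open Problems}

The degree of the polynomial in Corollary~\ref{c-pspace} depends on the
universal machine, in particular through the constant $B$ of
Lemma~\ref{l-board}. Is there a single exponent $k$ such that the true
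sentences reduce non-adaptively to every $R_{K_U}$ in time $O(n^k)$?

The machines of Section~\ref{s-upper} depend on the set $A$. Is there one
universal machine $U$ for which every decidable $A\ptt R_{K_U}$ is in
$\PSPACE/\poly$?

\end{document}
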